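\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\BB}{\mathbb}
\newcommand{\mcl}{\mathcal}
\newcommand{\ol}{\overline}
\newcommand{\ul}{\underline}
\newcommand{\ep}{\epsilon}
\newcommand{\bdy}{\partial}
\newcommand{\hh}{\mathsf h}
\newcommand{\ccM}{{\mathbf c_{\mathrm M}}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}

\title{The volume growth rate of discretized Liouville quantum gravity with matter central charge in $(1,25)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
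\maketitle

\begin{abstract}
Gwynne, Holden, Pfeffer and Remy discretized Liouville quantum gravity with matter central charge $\ccM\in(1,25)$ by a random tiling of the plane by dyadic squares. They proved that graph distance balls in this tiling grow faster than every power of the radius. We determine the growth in the whole range. For $\ccM\in(1,13]$, the ball of radius $r$ a.s.\ contains $e^{(\lambda+o(1))r}$ squares, for a deterministic $\lambda=\lambda(\ccM)\in(0,\infty)$. For $\ccM\in(13,25)$, all large balls are infinite. We also show that $\log(1/\lambda)\sim \pi\xi_c\sqrt{6/(\ccM-1)}$ as $\ccM\downarrow1$, where $\xi_c$ is the critical parameter of Liouville first passage percolation. Finally, we prove the conjecture of the same authors that the tiling is transient.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

Liouville quantum gravity (LQG) is a family of random surfaces built from the planar Gaussian free field (GFF). It is indexed by the matter central charge $\ccM<25$, or equivalently by the number $Q>0$ with $\ccM=25-6Q^2$. For $\ccM<1$, balls in the associated random planar maps have polynomial volume, and the exponent is the dimension of LQG~\cite{dg-dim}.

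For the supercritical phase $\ccM\in(1,25)$, Gwynne, Holden, Pfeffer and Remy~\cite{ghpr} proposed a planar map obtained by subdividing dyadic squares until their size, as measured by the GFF, falls below a threshold. Their main result on its geometry~\cite[Theorem 1.6]{ghpr} is that its ball $\mcl B_r$ of radius $r$ a.s.\ satisfies
\begin{equation}\label{eq-old}
\lim_{r\to\infty}\frac{\log\#\mcl B_r}{\log r}=\infty .
\end{equation}

Much has since been learned about this phase. The continuum metric was constructed by Ding and Gwynne~\cite{dg-tight,dg-unique} and Pfeffer~\cite{pfeffer}, and it has infinite Hausdorff dimension~\cite{pfeffer}. A variant of the tiling was related to Laplacian determinants in~\cite{apps}. Other planar maps for this phase, which have a branching structure by construction, were introduced in~\cite{ag,bgs}, and conjectures about random walk on such maps appear in~\cite{gs}. To our knowledge, however, \eqref{eq-old} has remained the best lower bound for $\#\mcl B_r$, and no upper bound was known. In this paper we find the order of growth for every $\ccM\in(1,25)$ and prove that an exact growth rate exists.

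\subsection{Definition of the model}

Fix $Q\in(0,2)$. For a closed dyadic square $S$, write $|S|$ for its side length, $v_S$ for its center and $S^+$ for its parent. Its \emph{level} is $\log_2(1/|S|)$. Let $\sigma_{z,\rho}$ be the uniform probability measure on $\bdy B_\rho(z)$. The \emph{circle of $S$} is its inscribed circle, and $\sigma_S:=\sigma_{v_S,|S|/2}$. For a field $g$ we write $g(\nu)$ for its pairing with a measure $\nu$, and $g_\rho(z):=g(\sigma_{z,\rho})$. The \emph{height} of $S$ is
\[
Y_S=Y_S(g):=g(\sigma_S)+Q\log|S| .
\]
We call $S$ \emph{heavy} if $Y_S>0$ and \emph{light} otherwise. It is \emph{exposed} if all of its strict ancestors are heavy, and it is a \emph{tile} if it is exposed and light. For a dyadic square $T\supset S$, we say that $S$ is \emph{exposed in $T$}, or is a \emph{tile of $T$}, if the same holds when only ancestors contained in $T$ are considered. Two squares are \emph{adjacent} if they have disjoint interiors and share a non-trivial segment. A \emph{path} of squares is a sequence in which consecutive squares are adjacent.

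Let $h$ be the whole-plane GFF with $h_1(0)=0$. Its covariance is $\log\frac{(|z|\vee1)(|w|\vee1)}{|z-w|}$. Fix $\ep>0$ and put
\[
\Phi:=h-\log\ep .
\]
The graph $\mcl S_h^\ep$ of~\cite{ghpr} is the adjacency graph of the tiles for $\Phi$. We let $\mcl B_r$ be the set of tiles within graph distance $r$ of a tile containing $0$.

\subsection{Main results}

\begin{thm}[Ball volume growth]\label{thm-main}
Let $\ccM\in(1,25)$ and $\ep>0$.
\begin{enumerate}[label=(\roman*)]
\item If $\ccM\in(1,13]$, equivalently $Q\in[\sqrt2,2)$, then there is a deterministic $\lambda=\lambda(\ccM)\in(0,\infty)$, not depending on $\ep$, such that a.s.
\[
\lim_{r\to\infty}\frac1r\log\#\mcl B_r=\lambda .
\]
Moreover, $\lambda$ is bounded on $(1,13]$.
\item If $\ccM\in(13,25)$, then a.s.\ some tile has infinite degree, and $\#\mcl B_r=\infty$ for all large $r$.
\end{enumerate}
\end{thm}

The value $13$ already appears in~\cite{ghpr}, as the point beyond which a line segment can meet infinitely many tiles, and we deduce (ii) from that result. The substance of the theorem is (i), which includes the borderline case $\ccM=13$.

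Our next result describes how exponential growth sets in at $\ccM=1$. Let $\xi_c$ be the critical parameter of Liouville first passage percolation (see Section~\ref{sec-metric}). It is known that $\xi_c\in[0.4135,0.4189]$~\cite{gp}. Put
\[
\omega:=\sqrt{4-Q^2}=\sqrt{(\ccM-1)/6}.
\]

\begin{thm}[The rate near $\ccM=1$]\label{thm-near}
As $\ccM\downarrow1$, we have $\lambda(\ccM)=\exp\big(-(\pi\xi_c+o(1))/\omega\big)$.
\end{thm}

The KPZ formula of~\cite{ghpr}, applied to an open set, gives the complex number $Q\pm \mathrm i\omega$. In~\cite[Question 6.5]{ghpr} it is asked whether such numbers have a geometric meaning. Theorem~\ref{thm-near} provides one for the imaginary part when $\ccM$ is close to $1$.

Our last result is~\cite[Conjecture 6.6]{ghpr}. By Theorem~\ref{thm-main}(ii), simple random walk is not defined when $\ccM>13$, so we state the result in a form which makes sense in the whole range.

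\begin{thm}[Transience]\label{thm-transient}
For each $\ccM\in(1,25)$ and $\ep>0$, a.s.\ $\mcl S_h^\ep$ has a subgraph of bounded degree on which simple random walk is transient. For $\ccM\in(1,13]$, a.s.\ $\mcl S_h^\ep$ is locally finite and simple random walk on it is transient.
\end{thm}

The heights behave like a branching random walk killed at zero, and several of our arguments are modeled on that theory. We use confinement to a strip~\cite{kesten}, ballot estimates of the kind behind the finite mean progeny at criticality~\cite{ab}, and embedded Galton--Watson trees~\cite{blsw,ghs}. The exponent $\pi/\omega$ has the same origin as the exponent for the near-critical survival probability in~\cite{ghs}.

Two features of the tiling have no counterpart there. First, a path can skip many scales in one step by using a large tile. We deal with this in Section~\ref{sec-upper}, after some preliminaries in Section~\ref{sec-prelim}. Second, $\#\mcl B_r$ is not monotone in the field, and a square may be crossed by the circles of many of its ancestors. So there is no evident supermultiplicativity. In Section~\ref{sec-branch} we show that, at a cost $e^{o(r)}$ in probability, the field can be modified near the end of a path so that the tiling starts afresh there. This turns a lower bound at one radius into an a.s.\ lower bound at all large radii. In Section~\ref{sec-rate} we estimate the rate and prove the theorems.

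\subsection{Basic notation}

We write $\BB S=[0,1]^2$, and $\mcl D_n$ for the set of dyadic squares of level $n$ in $\BB S$. For $S\in\mcl D_n$ and $0\le j\le n$, $S_j$ is the square of $\mcl D_j$ containing $S$. The open annulus with center $z$ and radii $a<b$ is $\BB A_{a,b}(z)$. The Dirichlet inner product is $(f,g)_\nabla=\frac1{2\pi}\int\nabla f\cdot\nabla g$.

We fix $Q_*\in(0,2)$ and assume that $Q\in[Q_*,2)$. Positive constants $c,C$ may change from line to line, and depend only on $Q_*$ unless we say otherwise. Events $E_r$ hold \emph{with superpolynomially high probability} (w.s.h.p.) if $\BB P[E_r^c]=O(r^{-p})$ for every $p$. We set
\[
\ul\lambda:=\liminf_{r\to\infty}\frac1r\log\#\mcl B_r ,
\]
which a priori is random.

\section{Preliminaries}\label{sec-prelim}

\subsection{Known facts}

We use two results of~\cite{ghpr}.
\begin{enumerate}[label=(\Alph*)]
\item\label{fact-conn} For fixed $z\neq w$, a.s.\ the $\mcl S_h^\ep$-distance from $z$ to $w$ is finite for all small $\ep$~\cite[Proposition 1.8]{ghpr}. This distance is monotone in $\ep$. Letting $z,w$ range over a countable dense set, we see that for each $\ep$ the graph $\mcl S_h^\ep$ is a.s.\ connected.
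\item\label{fact-kpz} If $Q<\sqrt2$ and $X$ is a deterministic line segment, then a.s.\ infinitely many squares of $\mcl S_h^\ep$ meet $X$ for all small $\ep$~\cite[Theorem 1.5]{ghpr}.
\end{enumerate}
By the Gaussian tail bound, for each fixed point a.s.\ all small enough dyadic squares containing it are light.

For a signed measure $\nu$, let $U\nu(x)=-\int\log|x-y|\,\nu(dy)$. If $\nu$ and $\nu'$ have total mass zero, then
\begin{equation}\label{eq-cov}
\Cov(h(\nu),h(\nu'))=\int U\nu\,d\nu' ,\qquad\text{and}\qquad U\sigma_{z,\rho}(x)=-\log(|x-z|\vee\rho).
\end{equation}
We freely use the Markov property of the GFF, the fact that $s\mapsto h_{e^{-s}}(z)$ evolves as a Brownian motion~\cite{ds}, and the Borell--TIS inequality. We also use the Cameron--Martin formula: for a GFF $g$ and a function $f$ in its Cameron--Martin space,
\begin{equation}\label{eq-cm}
\BB P[g\in E+f]=\BB E\Big[\mathbf 1_{\{g\in E\}}\,e^{-(g,f)_\nabla-(f,f)_\nabla/2}\Big].
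\end{equation}

\subsection{Reduction to the unit square}

Our reference fields are $\hh+b$, where $b$ is a deterministic constant and $\hh:=h-h_2(v_{\BB S})$.

\begin{lem}\label{lem-transfer}
Let $E$ be a set of fields which is determined by the restriction to $\BB S$. Let $z\in\BB Z^2$, $a\ge1$ and $Z:=\Phi_2(z+v_{\BB S})$. Then
\[
\BB P[\Phi(\cdot+z)\in E]^2\le C\int_{-a}^a\BB P[\hh+b\in E]\,db+C\,\BB P[|Z|>a-1].
\]
\end{lem}
\begin{proof}
There is a smooth compactly supported $f$ which equals $1$ near $z+\BB S$, has average zero on the unit circle, and satisfies $(f,f)_\nabla\le C$. By~\eqref{eq-cm} and the Cauchy--Schwarz inequality, $\BB P[\Phi(\cdot+z)\in E]^2\le C\,\BB P[\Phi(\cdot+z)+s\in E]$ for $s\in[0,1]$. The field $\Phi(\cdot+z)-Z$ has the law of $\hh$. Now integrate over $s$, and substitute $b=Z+s$ on the event $\{|Z|\le a-1\}$.
\end{proof}

Let $\mcl V_r(g)$ be the set of squares $S\ne\BB S$ which end a path of at most $r$ tiles of $\BB S$ whose first tile meets $\bdy\BB S$. Whenever we say that a statement about $\hh+b$ holds w.s.h.p.\ as $r\to\infty$, we mean uniformly over $|b|\le(\log r)^2$. Define
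\begin{equation}\label{eq-lambda}
\lambda:=\inf\big\{a\ge0:\ \#\mcl V_r(\hh+b)\le e^{ar}\text{ w.s.h.p.\ as }r\to\infty\big\}\in[0,\infty].
\end{equation}
This number depends only on $Q$.

\begin{prop}\label{prop-limsup}
Almost surely, $\limsup_{r\to\infty}r^{-1}\log\#\mcl B_r\le\lambda$.
\end{prop}
\begin{proof}
Let $\delta\in(0,1/2)$. There are at most $C4^{\delta N}$ dyadic squares $S\subset[-2^N,2^N]^2$ with $|S|\ge2^{(1-\delta)N}$. For each of them $\Var h(\sigma_S)\le CN$, so for large $N$ it is light with probability at most $e^{-cN}$, where $c$ does not depend on $\delta$. Hence, if $\delta$ is small, a.s.\ all of these squares are heavy for all large $N$. It follows that every light square lies in a tile, and that for large $r$ the tiles of $\mcl B_r$ lie in $B_{r^C}(0)$.

Suppose that a tile of $\mcl B_r$ is strictly contained in a unit square $T$, and consider a geodesic to it from the origin. The maximal final segment of this geodesic contained in $T$ starts with a tile meeting $\bdy T$. Therefore, for large $r$,
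\[
\#\mcl B_r\le r^C+\sum_{z\in\BB Z^2,\ |z|\le r^C}\#\mcl V_{r+1}(\Phi(\cdot+z)).
\]
For these $z$, the variable $Z$ of Lemma~\ref{lem-transfer} has variance $O(\log r)$. By that lemma, for each $a>\lambda$ all the summands are at most $e^{a(r+1)}$ w.s.h.p. The Borel--Cantelli lemma concludes the proof.
\end{proof}

\subsection{Tilting the field at a square}

Let $S\in\mcl D_n$ and $z=v_S$. Put $f_S(x):=Q\Cov(\hh(x),\hh(\sigma_S))$. By~\eqref{eq-cov}, we have $f_S=Q\log2+QU\sigma_S$ on $B_2(v_{\BB S})$, and $\Var\hh(\sigma_S)=(n+2)\log2$. The law of $\hh+f_S$ has density $\exp(Q\hh(\sigma_S)-\frac{Q^2}2\Var\hh(\sigma_S))$ with respect to that of $\hh$. Hence, for each set of fields $E$ and each $x\in\BB R$,
\begin{equation}\label{eq-tilt}
\BB P\big[\hh+b\in E,\ Y_S(\hh+b)>x\big]\le C\,2^{-nQ^2/2}e^{Q(b-x)}\,\BB P[\hh+b+f_S\in E].
\end{equation}

The sequence $V_j:=\hh_{2^{-j}}(z)+b$ is a random walk with $N(0,\log2)$ steps. Let $j\le n$ and $t\ge2$, and let $R\in\mcl D_j$ be contained in $B_{t|R|}(z)$. For example, we can take $R=S_j$ and $t=2$. Put $\eta_R:=\hh(\sigma_R)-\hh_{|R|}(z)$. Then
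\begin{equation}\label{eq-walk}
|Y_R(\hh+b+f_S)-V_j-\eta_R|\le Ct,\qquad |\Cov(\eta_R/t,\eta_{R'}/t')|\le C2^{-|j-j'|},
\end{equation}
where $(j',t',R')$ is a second such triple. The first bound holds since $\int U\sigma_S\,d\sigma_R=\int U\sigma_R\,d\sigma_S=j\log2+O(\log t)$. For the second, let $j\le j'$. The function $U(\sigma_R-\sigma_{z,|R|})$ is $3|R|^{-1}$-Lipschitz, while $\sigma_{R'}-\sigma_{z,|R'|}$ has mass zero and support of diameter at most $2t'|R'|$. So the bound follows from~\eqref{eq-cov}.

\subsection{A bump function and two seminorms}

The following function lets us lower the height of a square without lowering the height of any of its ancestors.

\begin{lem}\label{lem-bump}
There is $\phi\in C_c^\infty((0,1)^2)$ such that $\phi(\sigma_{\BB S})\le-1$, $\phi(\sigma_{x,\rho})\ge0$ for all $x\in\BB C$ and $\rho\ge1$, and $\phi(\sigma_{x,1})\ge1$ for each corner $x$ of $\BB S$.
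\end{lem}
\begin{proof}
Let $\chi\in C_c^\infty((0,1)^2)$ be non-negative and equal to $1$ on $[\frac1{10},\frac9{10}]^2$. Let $\Gamma\subset O:=(\frac18,\frac78)^2$ be a non-trivial closed arc of the circle of $\BB S$, and choose $A$ with $A\sigma_{\BB S}(\Gamma)>\chi(\sigma_{\BB S})$. Let $\theta_\delta\in C_c^\infty(O)$ take values in $[0,1]$, equal $1$ on $\Gamma$, and vanish outside the $\delta$-neighborhood of $\Gamma$.

Let $\gamma$ be a unit speed parametrization of a circle of radius at least $1$. On the arc where $|\gamma-v_{\BB S}|\le3/4$, the second derivative of $|\gamma-v_{\BB S}|^2$ is at least $1/2$. So the length of $\gamma$ in the support of $\theta_\delta$ is at most $C\sqrt\delta$. If $\gamma$ meets $O$, its length in $\{\chi=1\}$ is at least $1/40$. Thus for small $\delta$, the function $\chi-A\theta_\delta$ has positive average on all such circles which meet $O$, and non-negative average on the others. Its average on the circle of $\BB S$ is negative. The four unit circles centered at the corners meet $O$, so a large multiple of this function works.
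\end{proof}

For a dyadic square $T$, let $\iota_T$ be the map of the form $x\mapsto|T|x+z$ which takes $\BB S$ to $T$, and put $\phi_T:=\phi\circ\iota_T^{-1}$. Let
\[
W_T:=B_{2|T|}(v_T),\qquad W_T':=B_{3|T|/2}(v_T).
\]
Write $g=\mathring g^T+\bar g^T$, where $\bar g^T$ agrees with $g$ outside $W_T$ and is its harmonic extension inside $W_T$. If $\ol{W_T}$ misses the unit circle, then $\mathring\Phi^T$ is a zero-boundary GFF on $W_T$ which is independent of $\bar\Phi^T$. The same holds for $\hh$ when $T=\BB S$.

Let $n_0\ge4$ be the universal constant chosen in Lemma~\ref{lem-clear} below. Let $\Sigma_T$ be the finite set of measures $\sigma_{x,2^{i-1}|T|}\ne\sigma_T$, with $x\in\frac12|T|\BB Z^2$ and $0\le i\le n_0$, which charge $W_T$.

\begin{defn}
Let $[g]_T$ be the largest of the three quantities
\[
\sup_{x\in W_T'}|\bar g^T(x)-g(\sigma_T)|,\qquad\max_{\sigma\in\Sigma_T}|\mathring g^T(\sigma)|,\qquad\sup_\psi|(g,\psi\circ\iota_T^{-1})_\nabla| ,
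\]
where $\psi$ ranges over the functions in $C_c^\infty(W_{\BB S})$ with $\|\psi\|_{C^3}\le1$. For a dyadic square $S$ and $k\ge1$, let $\|g\|_{S,k}$ be the largest of the following quantities:
\begin{itemize}
\item $|g(\sigma_R)-g(\sigma_S)|$ and $|(g,\phi_R)_\nabla|$, for dyadic $R\subset S$ with $|R|\ge2^{-k}|S|$;
\item $[g]_T$, for dyadic $T$ with $|T|=2^{-k}|S|$ and $\ol{W_T}$ contained in the interior of $S$.
\end{itemize}
\end{defn}

These are seminorms which vanish on constants.

\begin{lem}\label{lem-norm}
\begin{enumerate}[label=(\roman*)]
\item The variable $[\hh]_T$ has a Gaussian tail, uniformly in $T$, and $\BB E\|\hh\|_{S,k}\le Ck^2$.
\item The seminorm $\|\cdot\|_{S,k}$ is a supremum of linear functionals $\ell$ with $|\ell(f)|\le Ck\|\nabla f\|_{L^2(S)}$.
\item Suppose that $|f(x)-f_0|\le a\log(8|T|/|x-y|)$ on $\ol{W_T}$, for a constant $f_0$ and a point $y\in\ol{W_T}$. Then $[f]_T\le Ca$. If the same bound holds on $S$, with $y\in S$ and with $|S|$ in place of $|T|$, then $\|f\|_{S,k}\le Cka$.
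\end{enumerate}
\end{lem}
\begin{proof}
By the trace and Poincar\'e inequalities and scaling, each functional in $[\cdot]_T$ is bounded by $C\|\nabla f\|_{L^2(W_T)}$. Similarly $|(f,\phi_R)_\nabla|\le C\|\nabla f\|_{L^2(R)}$ and $|f(\sigma_R)-f(\sigma_{R^+})|\le C\|\nabla f\|_{L^2(R^+)}$. Summing at most $k$ increments gives (ii).

The law of $[\hh]_T$ does not depend on $T$. It is finite, because $\bar\hh^T$ is harmonic in $W_T$ and $\mathring\hh^T\in H^{-1}(W_T)$. So (i) follows from Borell--TIS and a union bound over $O(4^k)$ squares.

Each functional in $[\cdot]_T$ is given by a signed measure $\nu$ on $\ol{W_T}$ of mass zero, with $\int\log(8|T|/|x-y|)\,|\nu|(dx)\le C$ for all $y\in\ol{W_T}$. For $\mathring g^T(\sigma)$ we use here that sweeping $\sigma|_{W_T}$ onto $\bdy W_T$ decreases the integral of a superharmonic function. This gives the first part of (iii). The second follows in the same way, on replacing $y$ by the nearest point of $\ol{W_T}$ or $R$ and using $\log(|S|/|T|)\le k$.
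\end{proof}

\section{Ball volume growth is at most exponential for $\ccM\le13$}\label{sec-upper}

Throughout this section $Q\ge\sqrt2$, the field is $\hh+b$ with $|b|\le(\log r)^2$, and constants are universal. Thus the factor $2^{-nQ^2/2}$ in~\eqref{eq-tilt} is at most $2^{-n}$. We will see that a short path can reach only about $2^n$ squares of level $n$.

\subsection{Skeletons}

An \emph{$r$-skeleton} consists of dyadic squares $R_0=\BB S,R_1,\dots,R_q$ in $\BB S$, with levels $0=\ell_0<\ell_1<\dots<\ell_q$, and positive integers $m_1,\dots,m_q$ with sum at most $r$. We require that each $R_i$ lies in the closed $\ell^\infty$-neighborhood of $\bdy R_{i-1}$ of radius $m_i|R_i|$. Write $d_i:=\ell_i-\ell_{i-1}$.

Each $S\in\mcl V_r$ is the last square of an $r$-skeleton in which $R_1,\dots,R_q$ are tiles. To see this, take a path from $\bdy\BB S$ to $S$. Let $R_1$ be the last of its largest tiles, let $R_2$ be the last of the largest tiles after $R_1$, and so on. Let $m_i$ be the number of tiles after $R_{i-1}$, up to and including $R_i$.

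Given $R_{i-1}$, $m_i$ and $d_i$, there are at most $Cm_i^22^{d_i}$ choices for $R_i$. The sum of $\prod_iCm_i^2$ over all sequences $(m_i)$ with sum at most $r$ is at most $C^r$. Therefore
\begin{equation}\label{eq-skel}
\#\{r\text{-skeletons with levels }\ell_1,\dots,\ell_q\}\le C^r2^{\ell_q}.
\end{equation}

For $n\ge1$, let $\mcl A_{r,n}$ be the set of $S\in\mcl D_n$ which contain the last square of some $r$-skeleton. If $i$ is the first index with $\ell_i\ge n$, then $R_0,\dots,R_{i-1},S$ is an $(r+1)$-skeleton, with last integer $1+m_i+\dots+m_q$. So~\eqref{eq-skel} gives
\begin{equation}\label{eq-access}
\#\mcl A_{r,n}\le2^n(Cn)^{r+1}.
\end{equation}

\begin{lem}\label{lem-depth}
With superpolynomially high probability, every square of $\mcl V_r$ has level at most $r^4$.
\end{lem}
\begin{proof}
Let $n=r^4$ and $H=r(\log r)^2$. If the conclusion fails, there is $S\in\mcl A_{r,n}$ such that $S_j$ is heavy for every $j\le n$. Note that $S_j\in\mcl A_{r,j}$ for $j\geq 1$. By~\eqref{eq-tilt} and~\eqref{eq-access}, the probability that some square of $\bigcup_{j\le n}\mcl A_{r,j}$ has height above $H$ is at most $e^{O(r\log r)-QH}$. For fixed $S$, \eqref{eq-tilt} and~\eqref{eq-walk} give
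\begin{align*}
\BB P[0<Y_{S_j}\le H\text{ for }1\le j\le n]
&\le C2^{-n}e^{2|b|}\Big(\BB P\big[\max_{1\le j\le n}|V_j|\le3H\big]+\BB P\big[\max_{j\le n}|\eta_{S_j}|>H\big]\Big)\\
&\le C2^{-n}e^{2|b|}\big(e^{-cn/H^2}+ne^{-cH^2}\big).
\end{align*}
For the first term we used the increments of $V$ over blocks of length $\lceil H^2\rceil$. Since $n/H^2=r^2/(\log r)^4$, a union bound over $S\in\mcl A_{r,n}$ concludes the proof.
\end{proof}

\subsection{A first moment bound}

\begin{prop}\label{prop-finite}
There is a universal constant $C$ such that $\lambda\le C$ for all $Q\in[\sqrt2,2)$.
\end{prop}
\begin{proof}
We use the standard ballot estimate
\begin{equation}\label{eq-ballot}
\BB P\big[V_j-V_0\ge-x\text{ for all }j\le d,\ V_d-V_0\le x\big]\le Cx^3d^{-3/2},\qquad x\ge1 .
\end{equation}
Indeed, on this event the first third of the walk stays above $-x$, the reversed last third stays above $-2x$, and, given these, the increment over the middle third lies in an interval of length $2x$. Each condition costs $Cx/\sqrt d$.

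Fix an $r$-skeleton. We claim that
\begin{equation}\label{eq-skel-prob}
\BB P[R_1,\dots,R_q\text{ are tiles of }\BB S]\le C^r2^{-\ell_q}\prod_{i=2}^{q-1}d_i^{-5/4}.
\end{equation}
Apply~\eqref{eq-tilt} with $S=R_q^+$ and $x=0$. It suffices to show that $\BB P[E]\le C^r\prod_{i=2}^{q-1}d_i^{-5/4}$, where $E$ is the event that every $R_i$, $i\geq 1$, is light and every $S_j$ is heavy for the field $\hh+b+f_S$.

We have $R_i\subset B_{t_i|R_i|}(v_S)$ with $t_i:=2+2\sum_{l>i}m_l2^{i-l}$, and $\sum_{i\geq 1}t_i\le4r$. For $2\le i\le q-1$, let $s_i:=t_{i-1}+t_i$, and let $H_i$ be the largest absolute value of the variables
\begin{equation}\label{eq-list}
\eta_{R_{i-1}}/t_{i-1},\qquad\eta_{R_i}/t_i,\qquad\eta_{S_j}\quad(\ell_{i-1}\le j\le\ell_i).
\end{equation}
For a sequence $a=(a_i)$ of positive integers, let $p(a)$ be the probability that $E$ occurs and $H_i\in[a_i-1,a_i)$ for all $i$. We bound $p(a)$ in two ways.

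First, on this event~\eqref{eq-walk} shows that the increments of $V$ on $[\ell_{i-1},\ell_i]$ satisfy the event in~\eqref{eq-ballot} with $x=Cs_ia_i$. These increments are independent for different $i$, so
\[
p(a)\le\prod_iC(s_ia_i)^3d_i^{-3/2}.
\]
Second, for each $i$ choose a variable from~\eqref{eq-list} and a sign, and call the result $\zeta_i$. There are at most $\prod_iCd_i$ choices. By~\eqref{eq-walk}, $|\Cov(\zeta_i,\zeta_{i'})|\le C2^{-|i-i'|}$. Hence $\sum_i(a_i-1)\zeta_i$ has variance at most $C\sum_i(a_i-1)^2$. For some choice this sum is at least $\sum_i(a_i-1)^2$, so
\[
p(a)\le\prod_iCd_ie^{-c(a_i-1)^2}.
\]
Multiply the first bound to the power $9/10$ by the second to the power $1/10$, and sum over $a$. This gives $\BB P[E]\le\prod_iCs_i^3d_i^{-5/4}$. Since $\sum_is_i\le8r$, \eqref{eq-skel-prob} follows.

Now $\sum_dd^{-5/4}<\infty$, and there are at most $r^8$ choices of $(d_1,d_q)$ when $\ell_q\le r^4$. By~\eqref{eq-skel} and~\eqref{eq-skel-prob}, the expected number of squares of $\mcl V_r$ with level at most $r^4$ is at most $C^r$. We conclude by Markov's inequality and Lemma~\ref{lem-depth}.
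\end{proof}

\subsection{Squares with a regular field}

We can restart the tiling only in squares where the field is not too wild.

\begin{defn}\label{def-target}
A dyadic square $S\subset\BB S$ is an \emph{$(r,K,k)$-target} for $g$ if the following hold.
\begin{itemize}
\item $S$ is exposed in $\BB S$, $|Y_S|\le K$ and $\|g\|_{S,k}\le K$.
\item There is a path $P_1,\dots,P_p,S$ with $0\le p\le r$, whose first square meets $\bdy\BB S$, in which each $P_i$ is a tile of $\BB S$ not contained in $S$.
\end{itemize}
\end{defn}

\begin{prop}\label{prop-target}
Let $m=\lceil r^{4/5}\rceil$, $K=r^{2/5}$ and $k=\lceil5\log_2r\rceil$. With superpolynomially high probability, there are at least $e^{-Cm}\#\mcl V_r-1$ squares with level in $[1,16r^4]$ which are $(r+m,K,k)$-targets.
\end{prop}
\begin{proof}
By Lemma~\ref{lem-depth}, we may assume that all squares of $\mcl V_{2r}$ have level at most $16r^4$.

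\medskip\noindent\textit{Step 1: Rows.}
Let $S\in\mcl V_r$ have level $n>2m$, and consider the horizontal line at height $|S|/3$ above its bottom side. This line contains no side of a dyadic square. Starting from $S$ and moving left or right along it, we can list the successive tiles of $\BB S$. The next tile a.s.\ exists until we reach $\bdy\BB S$, because the points where we leave a tile belong to a fixed countable set.

Among $S_{n-2m+1},\dots,S_n$, at least $m$ lie in the left half of their parent, or at least $m$ lie in the right half. In the first case, their right-hand siblings are exposed in $\BB S$, have disjoint interiors and are crossed by the line. So the first $m$ tiles $R_1,\dots,R_m$ to the right of $S$ lie in $S_{n-2m}$. The second case is symmetric. We call $R_1,\dots,R_m$ the \emph{row} of $S$. Its tiles belong to $\mcl V_{r+m}$. It is determined by $S$, the direction and the levels of its tiles. So for given $S$ there are at most $2(16r^4)^m$ possible rows.

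It suffices to show that w.s.h.p.\ every row contains a target. Indeed, at most $4^{2m}$ tiles have level at most $2m$, and a given target lies in $S_{n-2m}$ for at most $16r^44^{2m}$ squares $S$.

\medskip\noindent\textit{Step 2: Every row contains a target.}
Fix $S\in\mcl A_{r,n}$ and a possible row. Let $\nu_i:=\sigma_{R_i}-\sigma_{R_i^+}$, and define the seminorm
\[
\Theta(g):=\sum_{i=1}^m\big(\|g\|_{R_i,k}+|g(\nu_i)|\big).
\]
If $R_i$ is a tile, then $Y_{R_i}\le0<Y_{R_i^+}$, so $|Y_{R_i}|\le|g(\nu_i)|+2$. Hence, if this is the row of $S$ and it contains no target, then $\Theta\ge m(K-2)$ and $S^+$ is heavy.

For every $y$, the function $\log|\cdot-y|$ satisfies the hypothesis of Lemma~\ref{lem-norm}(iii) on $R_i$ with $a=C$, using the point of $R_i$ nearest to $y$. Also $|U\nu_i|\le C$. Averaging over $y$ gives $\Theta(f_{S^+})\le Cmk$. By Lemma~\ref{lem-norm}(i), $\BB E\,\Theta(\hh)\le Cmk^2$.

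The variable $\Theta(\hh)$ is a supremum of Gaussians of the form $\sum_i\ell_i(\hh)+\sum_i\pm\hh(\nu_i)$, with $\ell_i$ as in Lemma~\ref{lem-norm}(ii). The $R_i$ have disjoint interiors, so the first sum has variance at most $Cmk^2$. For the second, $|\nabla U\nu_i(x)|\le C/(|R_i|+|x-v_{R_i}|)$. So if $|R_j|\le|R_i|$, then
\[
|\Cov(\hh(\nu_i),\hh(\nu_j))|\le\frac{C|R_j|}{|R_i|+|v_{R_i}-v_{R_j}|}.
\]
For fixed $j$ and $t\ge1$, at most $Ct^2$ such indices $i$ give a denominator below $t|R_j|$. The sum over these $i$ is therefore at most $C\sqrt m$, and the second sum has variance at most $Cm^{3/2}$. By Borell--TIS,
\[
\BB P[\Theta(\hh+b+f_{S^+})\ge m(K-2)]\le e^{-cK^2\sqrt m}\le e^{-cr^{6/5}}.
\]
We apply~\eqref{eq-tilt} at $S^+$ and sum over $n$, $S$ and the row. By~\eqref{eq-access}, the total is at most $e^{O(r\log r)-cr^{6/5}}$.
\end{proof}

\section{A branching process inside the tiling}\label{sec-branch}

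We return to general $Q\in[Q_*,2)$. The goal of this section is the following statement.

\begin{prop}\label{prop-branch}
There are constants $k_0,L_0,C_0$ with the following property. Let $n,r\ge1$ and $k\ge\log_2n+k_0$ be integers, let $K\ge k\vee L_0$, and let $|b|\le K$. Put
\[
M:=\sum_{S\in\mcl D_n}\BB P\big[S\text{ is an $(r,K,k)$-target for }\hh+b,\ [\hh]_{\BB S}\le K\big],\qquad\mu:=\frac Mr\,e^{-C_0kK^2}.
\]
If $\mu>1$, then a.s.\ $\ul\lambda\ge(\log\mu)/(r+3k)$, and a.s.\ $\mcl S_h^\ep$ has a transient subgraph of bounded degree.
\end{prop}

We first find squares whose neighborhoods are missed by all large circles. We then show that the field in such a square can imitate $\hh+b$, and that a square from which to start a.s.\ exists. The branching process is built in Section~\ref{sec-gw}.

\subsection{Clear squares}

The \emph{collar} $\mcl C_T$ of a dyadic square $T$ is the set of dyadic squares $R\ne T$ with $|R|\ge|T|$ whose circle meets $W_T$. We call $T$ \emph{clear} if $|R|\le2^{n_0}|T|$ for all $R\in\mcl C_T$. This is a deterministic property. It implies that $\sigma_R\in\Sigma_T$ for $R\in\mcl C_T$.

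\begin{lem}\label{lem-clear}
There are universal constants $k_0>n_0\ge4$ with the following property. Let $T$ be clear, let $S\subset T$ be dyadic with $|S|=2^{-n}|T|$ and $n\ge1$, and let $k\ge\log_2n+k_0$. Then there is a clear square $\tau(S)$ of side $2^{-k}|S|$ such that $\ol{W_{\tau(S)}}$ lies in the interior of $S$.
\end{lem}
\begin{proof}
Choose $T'$ uniformly among the $4^k$ dyadic squares of side $2^{-k}|S|$ in $S$. The condition on $\ol{W_{T'}}$ fails with probability at most $C2^{-k}$. A circle of radius $\rho\ge|T'|$ meets $W_{T'}$ for at most $C\min(2^k,\rho/|T'|)$ choices of $T'$.

A dyadic square which is not contained in $S$, and whose circle meets the interior of $S$, is an ancestor of $S$. Since $T$ is clear, there are at most $n+n_0$ such squares. For $n_0<i\le k$, there are $4^{k-i}$ squares of side $2^i|T'|$ in $S$, and one of their circles meets $W_{T'}$ with probability at most $C2^{-i}$. So $T'$ is unsuitable with probability at most $C(n+n_0+1)2^{-k}+C2^{-n_0}$, where $C$ is absolute. This is less than $1$ if $n_0$ and then $k_0$ are large.
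\end{proof}

Since $k>n_0$, in the setting of the lemma
\begin{equation}\label{eq-miss}
\text{the circle of a dyadic square not contained in $S$ misses $W_{\tau(S)}$.}
\end{equation}

\subsection{Restarting the field}

Let $T$ be clear. A square $R\ne T$ is \emph{correct for $T$} if it is heavy and contains $T$, or it is light and does not contain $T$. We call $T$ \emph{open} if every square of $\mcl C_T$ is correct for $T$. We call $T$ \emph{$L$-ready} for $g$ if
\[
\big|\bar g^T(x)+Q\log|T|\big|\le L\ \text{ for }x\in W_T',\qquad|Y_R(\bar g^T)|\le L\ \text{ for }R\in\mcl C_T .
\]
The rescaled field $\Phi^{(T)}:=\Phi\circ\iota_T+Q\log|T|$ satisfies $Y_R(\Phi^{(T)})=Y_{\iota_T(R)}(\Phi)$.

\begin{lem}\label{lem-restart}
Let $T$ be clear, with $\ol{W_T}$ disjoint from the unit circle. Let $L\ge1$ and $|b|\le L$, and let $E$ be determined by the restriction to $\BB S$. On the event that $T$ is $L$-ready for $\Phi$,
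\[
\BB P\big[T\text{ is open},\ \Phi^{(T)}\in E\,\big|\,\bar\Phi^T\big]\ge e^{-CL^2}\,\BB P\big[\hh+b\in E,\ [\hh]_{\BB S}\le L\big].
\]
\end{lem}
\begin{proof}
We transport everything, including the collar, by $\iota_T^{-1}$. Write $\hh+b=G+u_0$ and $\Phi^{(T)}=G+u_1$ in law, where $G$ is a zero-boundary GFF on $W_{\BB S}$ and $u_0,u_1$ are harmonic there and independent of $G$. Fix $u_0$ and $u_1$. Let $E'$ be the set of $G$ for which the event on the right side occurs, and suppose that it is non-empty. Since $u_0(v_{\BB S})=b$, the bound $[\hh]_{\BB S}\le L$ gives $|u_0|\le3L$ on $W'_{\BB S}$.

The finitely many circles in $\Sigma_{\BB S}$ are distinct, and each has an arc in $W_{\BB S}\setminus\BB S$. So there are functions $\beta_\sigma\in C_c^\infty(W_{\BB S}\setminus\BB S)$ with $\beta_\sigma(\sigma')=\mathbf 1_{\{\sigma=\sigma'\}}$ for $\sigma,\sigma'\in\Sigma_{\BB S}$. Fix $\chi\in C_c^\infty(W'_{\BB S})$ with values in $[0,1]$ which equals $1$ near $\BB S$. Put
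\[
F:=\chi\,(u_0-u_1)+7L\sum_{R\in\mcl C_T}\pm\beta_{\sigma_R},
\]
with the plus sign exactly when $R\supset T$. By harmonicity, $\|F\|_{C^3}\le CL$.

Let $G\in E'$. The field $G+F+u_1$ equals $G+u_0$ near $\BB S$, so it belongs to $E$. For $R\in\mcl C_T$, the height $Y_R(G+F+u_1)$ differs from $\pm7L$ by at most $|Y_R(u_1)|+|G(\sigma_R)|+4L\le6L$. So $T$ is open for this field. Finally, $|(G,F)_\nabla|\le CL^2$ on $E'$, and~\eqref{eq-cm} gives $\BB P[G\in E'+F]\ge e^{-CL^2}\BB P[G\in E']$. Now average over $u_0$.
\end{proof}

\subsection{Finding a starting square}

\begin{lem}\label{lem-seed}
There is a constant $L_0\ge1$ and, for each $\ep$ and $Q$, a deterministic sequence of clear squares $T_i$, with $\ol{W_{T_i}}$ disjoint from the unit circle, such that the following holds. Let $E_i\subset\{T_i\text{ is open}\}$ be an event determined by $\Phi|_{\ol{W_{T_i}}}$ and the heights of the squares of $\mcl C_{T_i}$. Suppose that for some $p>0$ and all $i$, we have $\BB P[E_i\,|\,\bar\Phi^{T_i}]\ge p$ whenever $T_i$ is $L_0$-ready. Then a.s.\ there is an $i$ such that $E_i$ occurs and $T_i$ is exposed.
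\end{lem}
\begin{proof}
Let $z_i=(2^i,2^i)$ and $T_i=z_i+[0,s]^2$, where $s$ is a power of $2$ to be chosen and $i$ is large. The point $z_i$ is at distance at least $\frac15\min(|R|,2^i)$ from the circle of every dyadic square $R$. Indeed, if $|R|\le2^i$, then $z_i$ is a vertex of the grid of $R$. A larger square which does not contain $z_i$ is at distance at least $2^i$ from it. The remaining squares are $[0,2^j]^2$ for $j>i$, and their circles meet the diagonal at the coordinates $(2\pm\sqrt2)2^{j-2}$. Since $W_{T_i}\subset B_{3s}(z_i)$ and $n_0\ge4$, the square $T_i$ is clear.

Let $\zeta_i:=h_{2s}(v_{T_i})$. For $A>0$, let $G_i$ be the event that
\begin{itemize}
\item $|\bar h^{T_i}(x)-\zeta_i|\le A$ for $x\in W'_{T_i}$, and $|\bar h^{T_i}(\sigma)-\zeta_i|\le A$ for $\sigma\in\Sigma_{T_i}$;
\item $|h(\sigma_R)-\zeta_i|\le A+Q_*\log(|R|/s)$ for each strict ancestor $R\notin\mcl C_{T_i}$ of $T_i$.
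\end{itemize}
The probability of the first condition does not depend on $i$ or $s$. In the second, the variance is at most $\log(|R|/s)+C$. So we can fix $A=A(Q_*)$ with $\BB P[G_i]\ge1/2$. Choose $s$ such that $Q\log s-\log\ep\in(A+1,A+3]$. The event $G_i':=G_i\cap\{|\zeta_i|\le1\}$ is determined by $\bar\Phi^{T_i}$. On it, $T_i$ is $L_0$-ready with $L_0:=2A+4+2n_0$, and its strict ancestors outside the collar are heavy. Hence $T_i$ is exposed on $G'_i\cap E_i$.

We have $\Var\zeta_i=2i\log2+O(1)$, and $\Cov(\zeta_i,\zeta_j)=i\log2+O(1)$ for $i<j$. The event $G_i$ is an intersection of symmetric slabs, so \v Sid\'ak's inequality~\cite{sidak} gives $\BB P[G_i']\ge\BB P[G_i]\,\BB P[|\zeta_i|\le1]$. Thus for large $i<j$,
\[
\BB P[G_i'\cap E_i]\ge\frac{cp}{\sqrt i},\qquad\BB P[G_i'\cap G_j']\le\BB P[|\zeta_i|\le1,\ |\zeta_j|\le1]\le\frac C{\sqrt{ij}}.
\]
By the second moment form of the Borel--Cantelli lemma~\cite{ks}, infinitely many of the events $G_i'\cap E_i$ occur with positive probability. All the circles and disks involved in $G'_i\cap E_i$ leave every compact set as $i\to\infty$. So the event that infinitely many occur is unchanged when we add to $h$ a smooth compactly supported function with average zero on the unit circle. These functions are dense in the Cameron--Martin space, so the event has probability one.
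\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}(ii)]
Let $Q<\sqrt2$, and let $E$ be the event that infinitely many tiles of $\BB S$ meet the segment $[\frac13,\frac23]\times\{0\}$. By fact~\ref{fact-kpz} and reflection symmetry, $\BB P[h-\log\ep_0\in E]>0$ for some $\ep_0$. Lemma~\ref{lem-transfer}, with $\ep_0$ and a large $a$, gives $b$ such that $\BB P[\hh+b\in E]>0$. So the right side in Lemma~\ref{lem-restart} is positive for some $L\ge L_0$.

By Lemma~\ref{lem-seed}, there is a.s.\ an open exposed square $T$ with $\Phi^{(T)}\in E$. The square of the same size directly below $T$ belongs to $\mcl C_T$, so it is light and lies in a tile. This tile does not contain $T$, since $T$ is exposed. It is therefore adjacent to infinitely many tiles in $T$. By fact~\ref{fact-conn}, it is at finite distance from the origin.
\end{proof}

\subsection{Proof of Proposition~\ref{prop-branch}}\label{sec-gw}

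\noindent\textit{Step 1: Separating the targets from the paths.}
We use a random selection in the style of color-coding~\cite{ayz}. Put each square of $\mcl D_n$ into a set $\mcl R$ independently with probability $1/(r+1)$. For a target $S$, at most $r$ squares of $\mcl D_n$ contain one of the tiles $P_i$ of Definition~\ref{def-target}, and $S$ is not among them. With probability at least $1/(6r)$, the set $\mcl R$ contains $S$ and none of these squares. So there is a deterministic $\mcl R\subset\mcl D_n$ with
\begin{equation}\label{eq-color}
\sum_{S\in\mcl R}\BB P[\hh\in E_S]\ge\frac M{6r}.
\end{equation}
Here $E_S$ is the event that $[\hh]_{\BB S}\le K$ and that $S$ is a target for $\hh+b$ by way of tiles $P_i$ not contained in any square of $\mcl R$.

\medskip\noindent\textit{Step 2: Definition of the children.}
Let $T$ be clear, with $\ol{W_T}$ disjoint from the unit circle, and let $\mcl R_T:=\iota_T(\mcl R)$. For $S\in\mcl R_T$, fix $T'=\tau(S)$ as in Lemma~\ref{lem-clear}. There are $k$ dyadic squares $R$ with $T'\subsetneq R\subset S$. We call their $3k$ dyadic children which do not contain $T'$ the \emph{side squares} of $T'$. These $4k$ squares together form the \emph{funnel} of $T'$.

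Let $L:=C_1K$, for a constant $C_1\ge1$ chosen in Step 3. We say that $T'$ is a \emph{child} of $T$ if the following hold for $\Phi$.
\begin{enumerate}[label=(\alph*)]
\item $T$ is open.
\item $S$ is exposed in $T$. There is a path $P_1,\dots,P_p,S$ with $0\le p\le r$, whose first square meets $\bdy T$, in which each $P_i$ is a tile of $T$ not contained in a square of $\mcl R_T$.
\item Each square of the funnel of $T'$ which is not in $\mcl C_{T'}$ is correct for $T'$.
\item $T'$ is $L$-ready.
\end{enumerate}

\noindent\textit{Step 3: The mean number of children.}
We claim that if $T$ is $L$-ready, then its expected number of children given $\bar\Phi^T$ is at least $\mu$. Conditions (b)--(d) depend only on $\Phi^{(T)}|_{\BB S}$. We transport them to $\BB S$, keeping the names $S$ and $T'$. By Lemma~\ref{lem-restart} and~\eqref{eq-color}, the claim holds for a suitable $C_0$ once we show that
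\begin{equation}\label{eq-surgery}
\BB P\big[\text{(b)--(d) hold for }\hh+b,\ [\hh]_{\BB S}\le L\big]\ge e^{-CkK^2}\,\BB P[\hh\in E_S].
\end{equation}

Let $F:=5K\sum_R\phi_R$, where the sum is over the side squares of $T'$. The summands have disjoint supports in $S$, so $|F|\le CK$ and $(F,F)_\nabla\le CkK^2$. Suppose that $\hh\in E_S$. We check that $\hh+F$ satisfies the event in~\eqref{eq-surgery}.

By Lemma~\ref{lem-bump}, adding $F$ does not lower the height of any ancestor of $S$. It does not change the height of any square whose interior is disjoint from $S$. So (b) holds.

Before adding $F$, each $R\subset S$ with $|R|\ge|T'|$ has $|Y_R|\le2K+2k\le4K$. Adding $F$ lowers each side square by at least $5K$. It raises each of the other squares of the funnel by at least $5K$, since such a square is the parent of a side square and receives non-negative contributions from all of them. So (c) holds.

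Before adding $F$, the square $T'$ is $5K$-ready, because $[\hh]_{T'}\le K$ and its collar consists of subsquares of $S$. Since $|F|\le CK$, condition (d) and the bound $[\hh+F]_{\BB S}\le L$ hold if $C_1$ is large enough.

Finally, $|(\hh,F)_\nabla|\le15kK^2$ on $E_S$. So~\eqref{eq-surgery} follows from~\eqref{eq-cm}.

\medskip\noindent\textit{Step 4: Survival.}
Fix a root $T_0$ from the sequence in Lemma~\ref{lem-seed}. Define deterministic sets $\mcl T_0=\{T_0\}$ and $\mcl T_{j+1}=\{\tau(S):S\in\mcl R_T,\ T\in\mcl T_j\}$. The disks $W_T$ for $T\in\mcl T_j$ are disjoint, and each contains the disks of its possible children. Let $\mcl F_j$ be generated by $\Phi-\sum_{T\in\mcl T_j}\mathring\Phi^T$. This is a filtration. Given $\mcl F_j$, the fields $\mathring\Phi^T$ for $T\in\mcl T_j$ are independent zero-boundary GFFs.

Let $T\in\mcl T_j$. By~\eqref{eq-miss} and the definition of the collar, the circles involved in (a)--(c) miss all the disks of $\mcl T_{j+1}$, and the circles of $\mcl C_{T'}$ miss all of these disks except $W_{T'}$. So the set of children of $T$ is $\mcl F_{j+1}$-measurable. This set is also a function of $\mathring\Phi^T$, of $\bar\Phi^T|_{W_T}$ and of $(Y_R(\bar\Phi^T))_{R\in\mcl C_T}$. The last two are $\mcl F_j$-measurable, for the same reason.

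Let $Z_j$ be the number of descendants of $T_0$ in generation $j$, and suppose that $T_0$ is $L$-ready. By (d) and Step 3, given $\mcl F_j$ the variable $Z_{j+1}$ is a sum of $Z_j$ independent variables with values in $[0,4^n]$ and means at least $\mu$. Fix $\mu'\in(1,\mu)$. By boundedness and Chebyshev's inequality,
\[
\BB P[Z_{j+1}\ge\mu'Z_j\,|\,\mcl F_j]\ge\max\Big\{\frac{\mu-\mu'}{4^n},\ 1-\frac{16^n}{(\mu-\mu')^2Z_j}\Big\}\qquad\text{on }\{Z_j\geq 1\}.
\]
Taking the product over $j$, we find $p>0$, not depending on the root, such that
\begin{equation}\label{eq-survive}
\BB P\big[Z_j\ge(\mu')^j\text{ for all }j\,\big|\,\mcl F_0\big]\ge p .
\end{equation}

Choose $J$ with $p\lfloor(\mu')^J\rfloor>1$. The bound~\eqref{eq-survive} also applies to the descendants of each individual, conditionally independently within a generation. Looking at every $J$th generation and thinning with independent randomness, we obtain a Galton--Watson tree in which each individual has $\lfloor(\mu')^J\rfloor$ children with probability $p$, and none otherwise. A supercritical Galton--Watson tree is a.s.\ transient when it survives~\cite[Theorem 3.5 and Corollary 5.10]{lp}. Transience is preserved when edges are replaced by paths of bounded length and bounded overlap~\cite[Theorem 2.17]{lp}. So the family tree of $T_0$ is transient with conditional probability bounded below.

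Both this event and the event in~\eqref{eq-survive} imply that $T_0$ is open. By Lemma~\ref{lem-seed}, each of them a.s.\ occurs for some exposed root.

\medskip\noindent\textit{Step 5: From the family tree to the tiling.}
Suppose that $T_0$ is exposed. Call a descendant in generation $j\ge1$ \emph{fertile} if it has a child. A fertile square is open, so by (c) its whole funnel is correct. By (b) and induction, each fertile square is exposed and its side squares are tiles of $\mcl S_h^\ep$.

The side squares of $T'=\tau(S)$ fill the region between $\bdy T'$ and $\bdy S$. Since $T'$ lies in the interior of $S$, they form a connected subgraph, and they cover both of these boundaries. So if $T$ and its child $T'$ are fertile, their side squares together with the tiles $P_i$ in (b) form a connected subgraph of $\mcl S_h^\ep$.

It follows that the side squares of a fertile square in generation $j$ lie within distance $j(r+3k)$ of those of its ancestor in generation $1$. Different fertile squares have different side squares, and generation $j$ contains at least $4^{-n}Z_{j+1}$ fertile squares. By fact~\ref{fact-conn}, the finitely many side squares of fertile squares in generation $1$ are at finite distance from the origin. Hence a.s.\ $\ul\lambda\ge(\log\mu')/(r+3k)$. Now let $\mu'\uparrow\mu$.

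If the family tree is transient, then so is one of the finitely many trees formed by its fertile squares. Represent each fertile square by one of its side squares, and each edge $(T,T')$ by a simple path in the connected subgraph just described. These paths have at most $r+6k$ tiles. The regions $S\setminus\bigcup_{S'\in\mcl R_{\tau(S)}}S'$ have disjoint interiors for different individuals $\tau(S)$, so each tile lies on at most $4^n+1$ of the paths. The union of the paths therefore has bounded degree, and it is transient by~\cite[Theorem 2.17]{lp}. \qed

\section{Bounds for the growth rate}\label{sec-rate}

The idea of this section is as follows. Branching can be sustained only if the heights are allowed to range over an interval of length about $\pi/\omega$. At height $w$, crossing one annulus takes about $e^{\xi_cw}$ tiles when $Q$ is close to $2$. We obtain the second statement from the continuum metric, in the spirit of the comparisons in~\cite{dg-dim} and~\cite[Section 2.3]{ghpr}. In this section constants may also depend on the parameters $\xi$ and $\theta$ below.

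\subsection{Comparison with the LQG metric}\label{sec-metric}

For each $\xi>0$ there is an LQG metric $D_h$ with parameter $\xi$ and background charge $Q_\xi>0$~\cite{dg-tight,dg-unique}. It is a length metric, and paths of finite length are continuous. There is a number $\xi_c$ such that $Q_\xi>2$ for $\xi<\xi_c$ and $Q_\xi<2$ for $\xi>\xi_c$, and $Q_\xi\to0$ as $\xi\to\infty$.

We need one estimate. Fix $0<a_1<a_2$. Consider the distance across $\BB A_{a_1\rho,a_2\rho}(z)$, and the distance around it, meaning the infimal length of a loop which separates its boundary circles. Then w.s.h.p.\ as $A\to\infty$, uniformly in $z$ and $\rho$, both lie within a factor $A$ of $\rho^{\xi Q_\xi}e^{\xi h_\rho(z)}$. This is~\cite[Proposition 1.8]{pfeffer} together with the scale and translation covariance from~\cite{dg-unique}; a loop is obtained by joining finitely many crossings.

Fix $\zeta>0$ and $z\in\BB C$. By a union bound, w.s.h.p.\ as $A\to\infty$ the following holds for all dyadic $R$ with $|R|\le1$ which meet $B_3(z)$. The distances across and around $\BB A_{|R|,2|R|}(v_R)$ lie in
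\begin{equation}\label{eq-metric}
\big[A^{-1}|R|^{\xi Q_\xi+\zeta}e^{\xi h(\sigma_R)},\ A|R|^{\xi Q_\xi-\zeta}e^{\xi h(\sigma_R)}\big].
\end{equation}

In the next two lemmas, $\rho$ is a power of $2$ and the events do not depend on the additive constant of the field. Let $h^\dagger:=h-h_{|\cdot-z|}(z)$ be the lateral part of $h$ about $z$.

\begin{lem}\label{lem-cover}
Suppose that $Q_\xi<Q_*$. Let $\mathsf F_\rho(z)$ be the event that there is a family of at most $w^{3+\xi}e^{\xi w}$ dyadic squares with the following properties.
\begin{itemize}
\item Each square $R$ of the family meets $\ol{\BB A_{\rho/2,2\rho}(z)}$, has $|R|\le\rho/8$, and satisfies
\begin{equation}\label{eq-low}
h^\dagger(\sigma_R)+Q_*\log(|R|/\rho)\le-w .
\end{equation}
\item The interior of their union contains a path across $\BB A_{\rho/2,2\rho}(z)$ and a loop around $\BB A_{\rho,2\rho}(z)$.
\end{itemize}
Then $\mathsf F_\rho(z)$ holds w.s.h.p.\ as $w\to\infty$, uniformly in $z$ and $\rho$.
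\end{lem}
\begin{proof}
By scaling, we may assume that $\rho=1$ and $h_1(z)=0$. Take $A=w$ and $\zeta=\xi(Q_*-Q_\xi)/2$. Then w.s.h.p.\ \eqref{eq-metric} holds, $|h_t(z)|\le\log w$ for $t\in[1/4,3]$, and there are a path and a loop as required whose $D_h$-lengths are at most $2w$. Let $P$ be their union.

If $|R|\le1/8$ and $R$ meets $P$, then one of the two curves crosses $\BB A_{|R|,2|R|}(v_R)$. At each level these annuli have bounded overlap. So at each level, the lower bounds in~\eqref{eq-metric} for such $R$ sum to at most $Cw$. Multiplying by $w|R|^\zeta$ and summing over levels gives
\[
\sum_{R\cap P\ne\emptyset,\ |R|\le1/8}\big(|R|^{Q_*}e^{h(\sigma_R)}\big)^\xi\le Cw^2 .
\]
Hence at most $Cw^{2+\xi}e^{\xi w}$ of these squares violate~\eqref{eq-low}. Take the maximal ones among the remaining squares. Each has side $1/8$ or has a parent which violates~\eqref{eq-low}, so their number is as claimed. Their union contains a neighborhood of each point of $P$.
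\end{proof}

\begin{lem}\label{lem-cross}
Suppose that $Q_\xi>2$. Consider paths of distinct dyadic squares of side at most $\rho/100$, each meeting $\ol{\BB A_{\rho/4,\rho/2}(z)}$, whose union meets both boundary circles. Let $\mathsf G_\rho(z)$ be the event that every such path satisfies
\[
\sum_R\Big((|R|/\rho)^2\,e^{h(\sigma_R)-h_\rho(z)}\Big)^\xi\ge\frac1{2A^2}.
\]
Then $\BB P[\mathsf G_\rho(z)]\to1$ as $A\to\infty$, uniformly in $z$ and $\rho$.
\end{lem}
\begin{proof}
Again assume that $\rho=1$ and $h_1(z)=0$. Suppose that~\eqref{eq-metric} holds with $\zeta=\xi(Q_\xi-2)$, and that the distance across $\BB A_{0.3,0.4}(z)$ is at least $1/A$. Each square $R$ of the path lies in a Jordan domain of Euclidean diameter at most $0.04$ whose boundary has $D_h$-diameter at most $2A(|R|^2e^{h(\sigma_R)})^\xi$.

Keep only the domains which are maximal for inclusion. Their union is connected, and if two of them intersect then so do their boundaries. So the union of their boundaries is connected. It crosses $\BB A_{0.3,0.4}(z)$, and the triangle inequality gives the claim.
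\end{proof}

\subsection{Lower bound}

\begin{prop}\label{prop-lower}
Let $Q_\xi<Q_*$ and $\theta>\pi$. There is $w_0$ such that for all $Q\in[Q_*,2)$ and $w\ge w_0\vee(\theta/\omega)$, a.s.
\[
\ul\lambda\ge w^{-14-\xi}e^{-\xi w}
\]
and $\mcl S_h^\ep$ has a transient subgraph of bounded degree.
\end{prop}
\begin{proof}
Choose $\delta\in(0,1/2)$ with $(1-2\delta)\theta>\pi$. We apply Proposition~\ref{prop-branch} with
\[
n=\lceil w^{10}\rceil,\quad k=\lceil\log_2n\rceil+k_0,\quad K=w^2,\quad b=w/2,\quad r=\lceil(n+1)w^{3+\xi}e^{\xi w}\rceil .
\]
Let $t=n\log2$. Fix $S\in\mcl D_n$ with $S\subset[0,1/4]^2$, and let $z=v_S$. Put $X_s:=\hh_{e^{-s}}(z)-\hh_1(z)$ and $s(x):=\max(0,-\log|x-z|)$. Since $B_1(z)\subset W_{\BB S}$, the Brownian motion $(X_s)_{s\ge0}$ is independent of $\hh^*:=\hh-X_{s(\cdot)}$. On $B_1(z)$ we have $\hh^*=\hh^\dagger+\hh_1(z)$. We also note that
\begin{equation}\label{eq-logint}
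\int|s(x)-j\log2|\,\sigma_{S_j}(dx)\le C,\qquad0\le j\le n.
\end{equation}

\noindent\textit{Step 1: Two independent events.}
Let $E_1$ be the event that $|X_s-Qs|\le(\frac12-\delta)w$ for $s\le t$, and $|X_s-X_t|\le1+s-t$ for $s\ge t$. Brownian motion stays in $[-a,a]$ until time $t$ with probability at least $e^{-\pi^2t/(8a^2)}$. By Girsanov's theorem and the symmetry of this event,
\[
\BB P[E_1]\ge c\exp\Big(-\frac{Q^2t}2-\frac{\pi^2t}{2(1-2\delta)^2w^2}\Big).
\]
Let $E_2$ be the event that
\begin{itemize}
\item $|\hh_1(z)|\le\delta w/2$, and $|\hh^*(\sigma_{S_j})|\le\delta w/2$ for $0\le j\le n$;
\item $\|\hh^*\|_{S,k}\le w$ and $[\hh^*]_{\BB S}\le w$;
\item $\mathsf F_{2^{-j}}(z)$ occurs for $2\le j\le n+2$.
\end{itemize}
This event is determined by $\hh^*$. By~\eqref{eq-walk} and~\eqref{eq-logint}, the variables in the first condition have bounded variance. By Jensen's inequality, the expected seminorms of $\hh^*$ are at most those of $\hh$, which are $O(k^2)$. Together with Lemma~\ref{lem-cover}, this gives $\BB P[E_2]\ge1/2$ for large $w$.

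\medskip\noindent\textit{Step 2: On $E_1\cap E_2$, the square $S$ is a target.}
On $E_1$ we have $|X_s-Qs|\le(\frac12-\delta)w+1+3\max(0,s-t)$ for all $s$. So~\eqref{eq-logint} gives $|Y_{S_j}-w/2|\le(1-\delta)w/2+C$. For large $w$, it follows that $0<Y_{S_j}<w$ for all $j\le n$. By Lemma~\ref{lem-norm}(iii), $\|X_{s(\cdot)}\|_{S,k}\le Ck$ and $[X_{s(\cdot)}]_{\BB S}\le Cw$. So $\|\hh\|_{S,k}\le K$ and $[\hh]_{\BB S}\le K$.

Let $R$ belong to the family from $\mathsf F_{2^{-j}}(z)$. Then $R\subset B_1(z)$ and $s(x)=j\log2+O(1)$ on $R$. By~\eqref{eq-low},
\[
Y_R\le\frac w2+\frac{\delta w}2+\Big(\frac12-\delta\Big)w+C+\hh^\dagger(\sigma_R)+Q\log(2^j|R|)\le C-\frac{\delta w}2\le0 .
\]
So these families consist of at most $r$ light squares in total. The union of the corresponding paths and loops is connected. It meets the interior of $S$, and it leaves $\BB S$ because it surrounds $B_{1/4}(z)$.

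Take a polygonal curve in the interior of the union of these squares, from the complement of $\BB S$ to the interior of $S$, which avoids all corners of dyadic squares. Stop it when it first hits $S$, and keep the part after its last visit to $\bdy\BB S$. The light squares it passes through lie in tiles of $\BB S$. These tiles are not contained in $S$, and they do not contain $S$ because every $S_j$ is heavy. After erasing loops they give a path as in Definition~\ref{def-target}.

\medskip\noindent\textit{Step 3: Conclusion.}
There are $4^n/16=e^{2t}/16$ choices for $S$. Since $\omega\ge\theta/w$,
\[
M\ge c\exp\Big(\frac t2\Big(\omega^2-\frac{\pi^2}{(1-2\delta)^2w^2}\Big)\Big)\ge ce^{cw^8}.
\]
On the other hand, $\log r+C_0kK^2=O(w^4\log w)$. So $\log\mu\ge1$ for large $w$, and Proposition~\ref{prop-branch} gives both conclusions.
\end{proof}

\subsection{Upper bound}

\begin{prop}\label{prop-upper}
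Let $\xi\in(0,\xi_c)$ and $\theta\in(0,\pi)$. Then $\lambda\le Ce^{-\xi\theta/\omega}$ for all $Q$ close enough to $2$.
\end{prop}
\begin{proof}
Put $w=\theta/\omega$, $n=\lceil C_2re^{-\xi w}\rceil$ and $t=n\log2$, for a constant $C_2$ chosen below. No constant in this proof depends on $Q$. We show that w.s.h.p.\ no square of $\mcl V_r(\hh+b)$ has level above $n$. Then $\#\mcl V_r\le4^n$, which proves the proposition.

Let $S$ be uniform in $\mcl D_n$ and independent of $\hh$, and let $z=v_S$. Let $E$ be the event that $S$ strictly contains a square of $\mcl V_r(\hh+b+f_S)$. Since $4^n2^{-nQ^2/2}=e^{\omega^2t/2}$, \eqref{eq-tilt} shows that the probability we need to bound is at most
\begin{equation}\label{eq-need}
Ce^{2|b|}e^{\omega^2t/2}\,\BB P[E].
\end{equation}
Given $S$, the process $X_s:=\hh_{e^{-s}}(z)+b$ is a Brownian motion whose starting point is independent of its increments, and $V_j=X_{j\log2}$.

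\medskip\noindent\textit{Step 1: An occupation estimate.}
Fix $\theta<\theta_1<\theta_2<\pi$. Let $u$ be a $C^2$ function which equals $\cos(\theta_2x)$ on $[-\frac12,\frac12]$, such that $u$, $1/u$ and $u''$ are bounded. For a Brownian motion $X$, the process $u(X_t)\exp(-\int_0^t\frac{u''}{2u}(X_s)\,ds)$ is a martingale. By this and scaling, there is $\kappa>0$ such that for every interval $I$,
\begin{equation}\label{eq-occupation}
\BB P\big[X\text{ spends time at most $4\kappa t$ outside $I$ during }[0,t]\big]\le Ce^{-\theta_1^2t/(2|I|^2)}.
\end{equation}

\noindent\textit{Step 2: Most scales are good.}
Given $j_0$ and $A$, call $j\in\{0,\dots,n-1\}$ \emph{bad} if one of the following holds, and \emph{good} otherwise.
\begin{enumerate}[label=(\arabic*)]
\item $j<j_0$, or $j>n-7$, or $S_j$ meets $\bdy S_{j-j_0}$.
\item $|\hh(\sigma_R)-\hh_{2^{-j}}(z)|>A$ for some dyadic $R\subset S_{j-j_0}$ of level at most $j+7$, or $|X_s-V_j|>A$ for some $s\in[j\log2,(j+1)\log2]$.
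\item $\mathsf G_{2^{-j}}(z)$ fails for $\hh$.
\end{enumerate}
We claim that we can choose $j_0$ and then $A$ so that, outside an event of probability $Ce^{-cn}$, each condition holds for at most $\kappa n$ indices.

The square $S_j$ meets $\bdy S_{j-j_0}$ with probability at most $4\cdot2^{-j_0}$. These events are independent along each residue class modulo $j_0$. So the claim for (1) follows from a Chernoff bound.

For the first part of (2), choose $\lceil\kappa n/2\rceil$ indices $j$, and a square $R$ and a sign for each. There are at most $C^n$ choices. As in~\eqref{eq-walk}, the covariances of the chosen variables are at most $C2^{-|j-j'|}$ in absolute value, where $C$ depends on $j_0$. So their sum exceeds $A\kappa n/2$ with probability at most $e^{-cA^2n}$, which suffices for large $A$. The events in the second part of (2) are independent, and a Chernoff bound applies.

For (3) we use~\cite[Lemma 3.1]{gm}. It concerns radii $\rho_i$ with $\rho_{i+1}\le\rho_i/8$ and events determined by $(h-h_{\rho_i}(z))|_{\BB A_{\rho_i/8,3\rho_i/4}(z)}$. It states that if all their probabilities are close enough to $1$, then the proportion of failures among the first $N$ events exceeds a given positive number with probability at most $Ce^{-N}$. By Lemma~\ref{lem-cross}, this applies to each residue class of $j$ modulo $3$ once $A$ is large.

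\medskip\noindent\textit{Step 3: The walk is confined on $E$.}
Suppose that $E$ occurs, and fix a path of at most $r$ tiles from $\bdy\BB S$ into $S$. Let $j$ be good and $\rho=2^{-j}$. For the field $\hh+b+f_S$, every square $R$ as in (2) has $|Y_R-V_j|\le C$. Since $S_j$ is heavy, $V_j\ge-C$.

Suppose that $V_j>w$. If $Q$ is close to $2$, then $w$ is large and all these squares are heavy. As $j$ is good, $B_\rho(z)\subset S_{j-j_0}$. So every tile which meets $\ol{B_{\rho/2}(z)}$ has side at most $\rho/100$, and our path contains a crossing as in Lemma~\ref{lem-cross}. On each tile $R$ of this crossing, $f_S=Q\log(1/\rho)+O(1)$. Since $R$ is light and $Q<2$,
\[
\hh(\sigma_R)-\hh_\rho(z)+2\log(|R|/\rho)\le Y_R-V_j+C\le C-w .
\]
By the definition of $\mathsf G_\rho(z)$, the crossing has at least $ce^{\xi w}$ tiles. They lie in $\BB A_{\rho/8,3\rho/4}(z)$, so each tile is counted for at most three values of $j$. Hence at most $Cre^{-\xi w}$ good indices have $V_j>w$. We choose $C_2$ so that this number is at most $\kappa n$.

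Thus on $E$, outside the exceptional event of Step 2, $X$ spends time at most $4\kappa t$ outside $[-C,w+C]$ during $[0,t]$. By~\eqref{eq-occupation},
\[
\BB P[E]\le Ce^{-cn}+C\exp\Big(-\frac{\theta_1^2t}{2(w+C)^2}\Big).
\]
Recall that $\omega=\theta/w$ and $\theta<\theta_1$. So for each $Q$ close enough to $2$, \eqref{eq-need} decays exponentially in $r$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm-main}(i)]
Let $Q\in[\sqrt2,2)$ and define $\lambda$ by~\eqref{eq-lambda}. By Propositions~\ref{prop-lower}, \ref{prop-limsup} and~\ref{prop-finite}, a.s.
\[
0<\ul\lambda\le\limsup_{r\to\infty}\frac1r\log\#\mcl B_r\le\lambda\le C .
\]
It remains to show that a.s.\ $\ul\lambda\ge a$ for each $a\in(0,\lambda)$.

By the definition of $\lambda$, there is $p>0$ such that for infinitely many $r$ we can find $|b|\le(\log r)^2$ with $\BB P[\#\mcl V_r(\hh+b)>e^{ar}]\ge r^{-p}$. Take such an $r$, and let $m,K,k$ be as in Proposition~\ref{prop-target}. The event of that proposition and the event $\{[\hh]_{\BB S}\le K\}$ hold w.s.h.p. So there is $n\in[1,16r^4]$ such that the quantity $M$ of Proposition~\ref{prop-branch}, with $r+m$ in place of $r$, is at least $e^{ar-O(r^{4/5})}$.

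For large $r$, the conditions on $k$, $K$ and $b$ in Proposition~\ref{prop-branch} hold, and $kK^2=O(r^{4/5}\log r)$. Therefore a.s.
\[
\ul\lambda\ge\frac{ar-O(r^{4/5}\log r)}{r+m+3k}.
\]
Letting $r\to\infty$ along our sequence gives $\ul\lambda\ge a$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-near}]
Proposition~\ref{prop-upper} gives $\liminf_{Q\uparrow2}\omega\log(1/\lambda)\ge\pi\xi_c$. Conversely, let $\xi>\xi_c$ and $\theta>\pi$, and choose $Q_*\in(Q_\xi\vee\sqrt2,2)$. Proposition~\ref{prop-lower} with $w=\theta/\omega$ gives $\limsup_{Q\uparrow2}\omega\log(1/\lambda)\le\theta\xi$. Now let $\xi\downarrow\xi_c$ and $\theta\downarrow\pi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-transient}]
For the first statement, apply Proposition~\ref{prop-lower} with $Q_*=Q$ and with $\xi$ and $w$ large. If $\ccM\le13$, then $\mcl S_h^\ep$ is connected by fact~\ref{fact-conn} and has finite balls by Theorem~\ref{thm-main}, so it is locally finite. It is transient by Rayleigh monotonicity.
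\end{proof}

\section{Open questions}

Our proof gives no formula for $\lambda$, and we expect its value to depend on the details of the discretization.

\begin{ques}[Dependence on the central charge]
Is $\lambda$ continuous and strictly increasing on $(1,13]$?
\end{ques}

\begin{ques}[Lower order terms]
For $\ccM\in(1,13]$, what is the order of $\log\#\mcl B_r-\lambda r$? Is it different at $\ccM=13$?
\end{ques}

\end{document}
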